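\documentclass[letterpaper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\erf}{erf}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\e}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\begin{document}

\title[Distribution of the peak sidelobe level]{The distribution of the peak sidelobe level\\of binary sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M(A_n)$ be the largest magnitude of a nontrivial aperiodic autocorrelation of a uniformly random $A_n\in\{-1,+1\}^n$. Schmidt proved that $M(A_n)/\sqrt{n\log n}$ tends to $\sqrt2$ in probability and in expectation. It is shown that the fluctuations of $M(A_n)$ obey a Gumbel law. It is also shown that the probability of $M(A_n)\le\lambda\sqrt n$ is $\exp(-n\lambda^{O(1)}e^{-\lambda^2/2})$ for all $\lambda$ between an absolute constant and $\sqrt{2\log n}$. In particular, there are binary sequences of every length $n$ with peak sidelobe level $O(\sqrt n)$, which settles an old conjecture. Together with a recent theorem of OpenAI on Littlewood polynomials, the method improves this to $o(\sqrt n)$.
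\end{abstract}

\maketitle

\section{Introduction}

For $n>1$, the nontrivial \emph{aperiodic autocorrelations} of a binary sequence $A=(a_0,\dots,a_{n-1})\in\{-1,+1\}^n$ are the numbers
\[
C_u(A)=\sum_{j=0}^{n-u-1}a_ja_{j+u}\quad\text{for $0<u<n$},
\]
and its \emph{peak sidelobe level} is $M(A)=\max_{0<u<n}\abs{C_u(A)}$. We also write $f_A(\theta)=\sum_ja_je^{ij\theta}$, so that
\[
\abs{f_A(\theta)}^2=n+2\sum_{0<u<n}C_u(A)\cos u\theta.
\]

Denote by $\mu(n)$ the smallest peak sidelobe level that occurs at length $n$. Several authors have conjectured that $\mu(n)=O(\sqrt n)$, at least for infinitely many $n$ (see~\cite{JY,Mercer}). The order $\sqrt n$ has also been suggested as the truth~\cite{Schmidt14}, and a heuristic argument in~\cite{EKK} predicts that $\mu(n)/\sqrt n$ tends to about $0.435$. However, the known upper bounds have order $\sqrt{n\log n}$. Schmidt~\cite{Schmidt12} attained $\sqrt{2n\log(2n)}$ constructively, and Mercer~\cite{Mercer} proved that $\mu(n)\le\sqrt{2n(\log n-\log\log n+0.862)}$.

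Throughout, $A_n$ is uniformly distributed on $\{-1,+1\}^n$. After work of Moon and Moser~\cite{MM}, Mercer, and Alon, Litsyn, and Shpunt~\cite{ALS}, it was proved by Schmidt~\cite{Schmidt14} that $M(A_n)/\sqrt{n\log n}$ tends to $\sqrt2$ in probability and in expectation. Mercer~\cite{Mercer} then showed that, for each $\e>0$, the bound
\[
M(A_n)\le\sqrt{2n(\log n-(1-\e)\log\log n)}
\]
holds with probability tending to $1$. Our first result refines both parts of Schmidt's theorem and shows that the correct coefficient of $\log\log n$ is $3/2$.

\begin{theorem}
\label{thm:gumbel}
Write $\lambda_n=\sqrt{2\log n-3\log\log n-\log\pi}$ and let $\gamma$ be Euler's constant. Then, as $n\to\infty$,
\[
\Pr\bigg[\frac{M(A_n)}{\sqrt n}\le\lambda_n+\frac{x}{\lambda_n}\bigg]\to\exp(-e^{-x})\quad\text{for all $x\in\R$}
\]
and
\[
\frac{\E[M(A_n)]}{\sqrt n}=\lambda_n+\frac{\gamma+o(1)}{\lambda_n}.
\]
\end{theorem}

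Our main result follows the distribution down to the scale $\sqrt n$.

\begin{theorem}
\label{thm:tail}
There is an absolute constant $\lambda_0$ such that, whenever $\lambda_0\le\lambda\le\sqrt{2\log n}$,
\[
\exp\big(-\lambda^{30}ne^{-\lambda^2/2}\big)\le\Pr\big[M(A_n)\le\lambda\sqrt n\big]\le2\exp\big(-\lambda^{-8}ne^{-\lambda^2/2}\big).
\]
In particular, $\mu(n)=O(\sqrt n)$.
\end{theorem}

For example, if $0<c<\sqrt2$ is fixed, then $M(A_n)\le c\sqrt{n\log n}$ has probability $\exp(-n^{1-c^2/2+o(1)})$. The construction behind the lower bound can also start from a sequence that is far from random.

\begin{theorem}
\label{thm:flat}
Let $\rho>0$ be smaller than a suitable absolute constant, let $n\ge2\rho^{-100}$, and put $m=n-2\lceil\rho n\rceil$. If some binary sequence $a$ of length $m$ satisfies $\max_\theta\abs{f_a(\theta)}^2\le(1+\rho^8)m$, then
\[
\mu(n)=O\big(\sqrt{\rho\log(1/\rho)\,n}\big),
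\]
where the implied constant is absolute.
\end{theorem}

A recent preprint of OpenAI~\cite[Thm.~1.1]{OpenAI} shows that, for every $\eta>0$ and all sufficiently large $m$, there is a binary sequence $a$ of length $m$ with $\max_\theta\abs{f_a(\theta)}\le(1+\eta)\sqrt m$. (A Lean formalisation of this statement is reported alongside the preprint.) It follows that $\sqrt n$ is not the order of $\mu(n)$.

\begin{corollary}
As $n\to\infty$, we have $\mu(n)/\sqrt n\to0$.
\end{corollary}

Only this corollary depends on~\cite{OpenAI}. We do not determine the order of $\mu(n)$, nor the exact power of $\lambda$ in Theorem~\ref{thm:tail}; Theorem~\ref{thm:gumbel} suggests that this power is $\lambda^{-3}$.

Gumbel limits for maxima of sample autocovariances were obtained by Xiao and Wu~\cite{XW} when the number of shifts is $O(n^\eta)$ with $\eta<1$. Here the maximum comes from shifts of order $n/\log n$, and we use a coupling with independent random walks. The upper bound in Theorem~\ref{thm:tail} compares entropy with martingale drift, in the spirit of Marton~\cite{Marton}.

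For the lower bound, we replace a small proportion of the entries of a sequence by correlated signs. On average, this cancels any prescribed part of the autocorrelations whose cosine polynomial is uniformly small. It also creates noise. The key point is that the noise splits, with no loss of $\log n$, into a bounded part and a part that can be cancelled in the next round. Correction in rounds of decreasing size goes back to Spencer~\cite{Spencer} and to Kim and Roche~\cite{KR}, who treated linear forms. The signs come from Krivine's use of the arcsine law~\cite{Krivine}. The splitting rests on Maurey's sampling method, applied much as in work on subsampled Fourier matrices~\cite{RV,HR}.

\section{Preliminary Results}

This section has three aims. Proposition~\ref{pro:moments} counts the large autocorrelations of $A_n$, Proposition~\ref{pro:upper} is the upper bound in Theorem~\ref{thm:tail}, and Proposition~\ref{pro:correct} describes the correction procedure.

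We write $X\ll Y$ for $X=O(Y)$, and $X\asymp Y$ if also $Y\ll X$. Implied constants are absolute unless stated otherwise. The definitions of $C_u$ and $f$ apply to all real vectors, and $C(x)=(C_u(x))_{0<u<n}$ for $x\in\R^n$. Vectors are extended by zeros when necessary. For vectors, $\norm{\cdot}_p$ is the usual $\ell^p$ norm, and for functions it is the $L^p$ norm with respect to $d\theta/2\pi$. For matrices, $\norm{\cdot}$ is the operator norm.

\subsection{~}

Let $S_m$ be a sum of $m$ independent uniform signs. By revealing the entries of $A_n$ in order, we see that $C_u(A_n)$ is distributed as $S_{n-u}$. Hoeffding's inequality therefore gives
\begin{equation}
\Pr\big[\abs{C_u(A_n)}>t\big]\le2e^{-t^2/(2(n-u))}\quad\text{for $t\ge0$}.\label{eqn:hoeffding}
\end{equation}

\begin{lemma}[Cram\'er, see {\cite[Ch.~VIII]{Petrov}}]
\label{lem:cramer}
Let $\Phi$ be the standard normal distribution function. Then
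\[
\Pr[S_m>x\sqrt m]=\Phi(-x)\big(1+O(x^3/\sqrt m)\big)\quad\text{for $1\le x\le m^{1/6}$}.
\]
\end{lemma}

\begin{lemma}
\label{lem:coupling}
Fix $k$ and let $n$ be sufficiently large. For distinct shifts $u_1,\dots,u_k$, one can couple $A_n$ with mutually independent $Y_1,\dots,Y_k$, where $Y_i$ is distributed as $S_{n-u_i}$, so that
\[
\Pr\big[\max_i\abs{C_{u_i}(A_n)-Y_i}>n^{2/5}\big]\le\exp(-n^{1/10}).
\]
\end{lemma}
\begin{proof}
Take independent simple random walks $W_v$, indexed by $v\in\{-1,0,1\}^k$. For $t=0,\dots,n-1$ in turn, put $v_t=(a_{t-u_1},\dots,a_{t-u_k})$ and let $a_t$ be the first unused step of $W_{v_t}$. This generates $A_n$. If $N_v$ counts the $t$ with $v_t=v$, then
\[
\big(C_{u_i}(A_n)\big)_i=\sum_ta_tv_t=\sum_vW_v(N_v)\,v.
\]
Let $v'_0,\dots,v'_{n-1}$ be independent of each other and of the walks, with $v'_t$ distributed as $v_t$. Let $N'_v$ be the corresponding counts and put $(Y_i)_i=\sum_vW_v(N'_v)v$. This vector is distributed as $\sum_tv'_t$. Since the entries of each $v_t$ are independent, the $Y_i$ have the required joint distribution.

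We have $\E[N_v]=\E[N'_v]$, and each $a_j$ affects at most $k$ of the $v_t$. By the bounded differences inequality, all $N_v$ and $N'_v$ lie within $n^{2/3}$ of their means, except with probability $\exp(-c_kn^{1/3})$ for some $c_k>0$. By Hoeffding's inequality, each $W_v$ oscillates by at most $3^{-k}n^{2/5}$ on the corresponding interval, except with probability $\exp(-c_kn^{2/15})$. The lemma follows.
\end{proof}

\begin{proposition}
\label{pro:moments}
Let $Z$ be the number of $u$ with $\abs{C_u(A_n)}>\lambda\sqrt n$ and put $\Lambda=\E[Z]$. Then, uniformly for $\sqrt{\log n}\le\lambda\le2\sqrt{\log n}$,
\[
\Lambda\sim\sqrt{8/\pi}\;n\lambda^{-3}e^{-\lambda^2/2}\quad\text{as $n\to\infty$},
\]
and $\E[Z(Z-1)\cdots(Z-k+1)]=\Lambda^k(1+O_k(n^{-1/11}))$ for each fixed $k\ge1$.
\end{proposition}
\begin{proof}
Put $x_u=\lambda\sqrt{n/(n-u)}$. Lemma~\ref{lem:cramer} and~\eqref{eqn:hoeffding} give
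\[
\Lambda=\big(1+O(n^{-1/3})\big)\sum_{0<u\le n/2}2\Phi(-x_u)+O(ne^{-\lambda^2}).
\]
Use $\Phi(-x)\sim e^{-x^2/2}/(x\sqrt{2\pi})$ and substitute $u=2nt/\lambda^2$. By dominated convergence, the sum is asymptotic to
\[
\sqrt{2/\pi}\,\lambda^{-1}e^{-\lambda^2/2}\cdot\frac{2n}{\lambda^2}\int_0^\infty e^{-t}\,dt.
\]
This proves the first claim and shows that the term $O(ne^{-\lambda^2})$ is $O(n^{-1/3}\Lambda)$. Changing $\lambda$ by $n^{-1/10}$ multiplies each $\Phi(-x_u)$ in the sum, and hence $\Lambda$, by $1+O(n^{-1/11})$.

The factorial moment is the sum, over distinct $u_1,\dots,u_k$, of the probability that all $\abs{C_{u_i}(A_n)}$ exceed $\lambda\sqrt n$. By Lemma~\ref{lem:coupling}, this probability lies between the two products $\prod_i\Pr[\abs{Y_i}>(\lambda\pm n^{-1/10})\sqrt n]$, up to an error of $\exp(-n^{1/10})$. The total error is negligible because $\Lambda\ge n^{-2}$. Including tuples with a repeated shift changes the sums of these products by $O_k(e^{-\lambda^2/2}\Lambda^{k-1})=O_k(\lambda^3\Lambda^k/n)$. The second claim follows.
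\end{proof}

\subsection{~}

We shall use Freedman's inequality~\cite{Freedman} in the following form. If $X$ is a sum of martingale differences of magnitude at most $2$ and $V$ is the sum of their conditional variances, then
\begin{equation}
\Pr\big[\abs X\ge t\,\cap\,V\le v\big]\le2e^{-t^2/(2v+2t)}\quad\text{for $t,v>0$}.\label{eqn:freedman}
\end{equation}

\begin{proposition}
\label{pro:upper}
Let $\lambda$ be sufficiently large, let $n\ge e^{\lambda^2/2}$, and put $H=\lambda^{-8}ne^{-\lambda^2/2}$. Then $\Pr[M(A_n)\le\lambda\sqrt n]\le2e^{-H}$.
\end{proposition}
\begin{proof}
Suppose that the probability exceeds $2e^{-H}$.

\emph{Fixing the large Fourier coefficients.} Let $\Theta$ consist of the $2n$ multiples of $\pi/n$ modulo $2\pi$ and put $L=\lceil16\lambda^2\rceil$. For a binary sequence $a$ and $\theta\in\Theta$, write $s_\theta=\abs{f_a(\theta)}^2/n$. Let $k_\theta=\lfloor s_\theta\rfloor$ if $s_\theta\ge L$ and $k_\theta=0$ otherwise.

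For $\Omega\subseteq\Theta$, we have $\sum_{\theta\in\Omega}s_\theta=a^TQa$, where $Q$ is positive semidefinite with trace $\abs\Omega$ and $\norm Q\le2$. For uniform $a$ and an independent standard Gaussian vector $G$,
\[
\E\big[e^{a^TQa/8}\big]=\E\big[e^{\ip a{Q^{1/2}G}/2}\big]\le\E\big[e^{G^TQG/8}\big]=\det(I-Q/4)^{-1/2}\le e^{\abs\Omega/4}.
\]
Hence
\[
\E\big[e^{\sum_\theta k_\theta/16}\big]\le\sum_{\Omega\subseteq\Theta}\E\big[e^{\sum_{\theta\in\Omega}(s_\theta/8-L/16)}\big]\le\big(1+e^{1/4-L/16}\big)^{2n}\le e^H,
\]
so that $\sum k_\theta>32H$ has probability at most $e^{-H}$. The number of possible vectors $(k_\theta)$ with $\sum k_\theta\le32H$ is at most $e^{32H}(1+\sum_{j\ge L}e^{-j})^{2n}\le e^{33H}$. Thus there is a set $\mathcal E$ of at least $2^ne^{-34H}$ sequences, all satisfying $M(a)\le\lambda\sqrt n$ and sharing one vector $(k_\theta)$ with $\sum k_\theta\le32H$. From now on, $a$ is uniform on $\mathcal E$.

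\emph{The drift.} Put $\beta_t=\E[a_t\mid a_0,\dots,a_{t-1}]$ and $\xi=a-\beta$. Then $\prod_t(1+a_t\beta_t)=2^n/\abs{\mathcal E}\le e^{34H}$. The conditional expectation of $(1+a_t\beta_t)^{-1/2}$, given $a_0,\dots,a_{t-1}$, is
\[
\tfrac12\big(\sqrt{1+\beta_t}+\sqrt{1-\beta_t}\big)\le e^{-\beta_t^2/8}.
\]
Therefore
\begin{equation}
\E\big[e^{\norm\beta_2^2/8}\big]\le e^{17H},\quad\text{and so}\quad\E\big[\norm\beta_2^2\big]\le136H.\label{eqn:drift}
\end{equation}
Write $C_u(a)=X_u+w_u+d_u$, where
\[
X_u=\sum_t\xi_ta_{t-u},\qquad w_u=\frac12\sum_{\theta\in\Theta}k_\theta\cos u\theta,\qquad d_u=\frac1{2n}\sum_{\theta\in\Theta}F(\theta)e^{-iu\theta},
\]
and $F(\theta)=f_\beta(\theta)\overline{f_a(\theta)}-nk_\theta$. Note that $w_u$ is not random. If $k_\theta=0$, then $\abs{F(\theta)}^2\le Ln\abs{f_\beta(\theta)}^2$. Otherwise, we use
\[
F(\theta)=n(s_\theta-k_\theta)-f_\xi(\theta)\overline{f_a(\theta)}
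\]
and $\E[\abs{f_\xi(\theta)}^2]\le n$ to get $\E[\abs{F(\theta)}^2]\le6n^2k_\theta$. By Parseval's identity and~\eqref{eqn:drift},
\begin{equation}
\sum_{0<u<n}\E[d_u^2]\le Ln\E\big[\norm\beta_2^2\big]+3n\sum_\theta k_\theta\ll\lambda^2nH.\label{eqn:d_upper}
\end{equation}

\emph{The martingale.} Generate $a$ by $a_t=\sign(U_t+\beta_t)$, where the $U_t$ are independent and uniform on $[-1,1]$. Let $0<u\le n/\lambda^2$. Then $Y_u=\sum_t\sign(U_t)a_{t-u}$ is distributed as $S_{n-u}$. Moreover, $X_u-Y_u$ is a sum of martingale differences of magnitude at most $2$ and conditional variances at most $2\abs{\beta_t}$. By~\eqref{eqn:drift},
\[
\Pr\big[\norm\beta_1>n\lambda^{-5}\big]\le\Pr\big[\norm\beta_2^2>n\lambda^{-10}\big]\le e^{17H-n\lambda^{-10}/8}\le e^{-\lambda^2},
\]
so that~\eqref{eqn:freedman} gives
\[
\Pr\big[\abs{X_u-Y_u}>\sqrt n/\lambda\big]\le e^{-\lambda^2}+2e^{-\lambda^3/5}.
\]
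By Lemma~\ref{lem:cramer} and the symmetry of $Y_u$, the event $\abs{Y_u+w_u}>(\lambda+2/\lambda)\sqrt n$ has probability $\gg\lambda^{-1}e^{-\lambda^2/2}$. The same therefore holds for the event $\abs{X_u+w_u}>(\lambda+1/\lambda)\sqrt n$, on which $\abs{d_u}>\sqrt n/\lambda$. Summing over $u\le n/\lambda^2$, we obtain
\[
\sum_{0<u<n}\E[d_u^2]\gg n^2\lambda^{-5}e^{-\lambda^2/2}=\lambda^3nH.
\]
This contradicts~\eqref{eqn:d_upper} for large $\lambda$.
\end{proof}

\subsection{~}

We now prepare the splitting of the noise. For $x,x'\in\R^n$, define $B(x,x')\in\R^{n-1}$ by
\[
B_u(x,x')=\sum_j(x_jx'_{j+u}+x'_jx_{j+u}),
\]
so that $C(x+x')=C(x)+B(x,x')+C(x')$. For $w\in\R^{n-1}$, put
\[
\norm w_*=n^{-1/2}\max_\theta\bigg\lvert\sum_{0<u<n}w_u\cos u\theta\bigg\rvert.
\]
Call $\sigma$ \emph{dyadic} if $\sigma=2^{-i}$ for a positive integer $i$. For dyadic $\sigma$, define a norm on $\R^{n-1}$ by
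\begin{equation}
N_\sigma(y)=\min_{y=z+w}\max\big\{\norm z_\infty,\ \sigma^{-1/16}\norm w_*,\ (\sigma n)^{-1/2}\norm w_2\big\}.\label{eqn:def_N}
\end{equation}
Call a random vector $\xi\in\R^n$ \emph{subgaussian} if $\E[e^{\ip t\xi}]\le e^{\norm t_2^2/2}$ for all $t\in\R^n$. In this case $\E[\ip t\xi^2]\le\norm t_2^2$ and $\E[\ip t\xi^{16}]\ll\norm t_2^{16}$. In particular, $\E[\norm{f_\xi}_{16}]\ll\sqrt n$.

\begin{lemma}
\label{lem:split}
There is a seminorm $\nu$ on $\R^{n-1}$ with the following properties.
\begin{enumerate}
\item Let $\sigma$ be dyadic, let $K\ge0$ and $y\in\R^{n-1}$, and put $v_u=\max\{\abs{y_u}-K,0\}$. Then
\[
N_\sigma(y)\le K+\frac{\norm v_1}{\sigma n}+\frac{\norm v_2}{\sqrt{\sigma n}}+\sigma^{1/20}\nu(y).
\]
\item If $b\in\R^n$ is fixed and $\xi$ is subgaussian, then $\E[\nu(B(b,\xi))]\ll\norm{f_b}_{16}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the convex hull of the at most $16n$ vectors
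\begin{equation}
\pm2n^{-1/2}(\cos u\theta)_{0<u<n}\quad\text{for $\theta\in\tfrac{\pi}{4n}\Z$}.\label{eqn:atoms}
\end{equation}
Bernstein's inequality for trigonometric polynomials gives $\norm w_*\le\max_{g\in P}\ip gw$. Hence $P$ contains the unit ball of the norm dual to $\norm\cdot_*$. For dyadic $\tau$, write $s=\tau n$ and let
\[
\chi_\tau(t)=\sign(t)\min\big\{\max\{\abs t-1/s,0\},\,1/s\big\},
\]
applied to vectors entrywise. Let $\mathcal G_\tau$ be the set of $g\in\tau^{-1/16}P$ having at most $20s$ entries of magnitude greater than $1/(2s)$. Define
\[
\nu_\tau(y)=\sup_{g\in\mathcal G_\tau}\abs{\ip{\chi_\tau(g)}y}\quad\text{and}\quad\nu(y)=\sum_{\tau\text{ dyadic}}\tau^{-1/20}\nu_\tau(y).
\]
The entries of each $g\in\mathcal G_\tau$ have magnitude at most $2\tau^{-1/16}n^{-1/2}$. Thus $\nu_\tau=0$ unless $\tau\gg n^{-8/15}$, and so the sum is finite.

\emph{Part (1).} Put $s_0=\sigma n$. The unit ball of $N_\sigma$ is the sum of a cube and an intersection of two balls. By duality, $N_\sigma(y)=\ip gy$ for some $g=g'+g''$ with
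\[
g'\in\sigma^{-1/16}P\quad\text{and}\quad\norm g_1+\sqrt{s_0}\,\norm{g''}_2\le1.
\]
For $\tau\le\sigma$, at most $4s$ entries of $g$ and at most $16s^2/s_0\le16s$ entries of $g''$ exceed $1/(4s)$ in magnitude. Hence $g'\in\mathcal G_\tau$. Put $h=g-\sum_{\tau\le\sigma}\chi_\tau(g')$, so that
\[
\ip gy\le\ip hy+\sigma^{1/20}\nu(y).
\]
The vector $h-g''$ is obtained by truncating the entries of $g'$ to $[-1/s_0,1/s_0]$. We claim that $\abs{h_u}\le\abs{g_u}+s_0(g''_u)^2$. This is clear if $\abs{g'_u}\le1/s_0$. If, say, $g'_u>1/s_0$, then either $g''_u\ge-1/s_0$ and $0\le h_u\le g_u$, or $g''_u<-1/s_0$ and $\abs{h_u}\le\abs{g''_u}\le s_0(g''_u)^2$. This proves the claim, which implies $\norm h_1\le1$. Therefore
\[
\ip hy\le K+\sum_u\abs{h_u}v_u\le K+\norm v_1/s_0+\norm{g''}_2\norm v_2,
\]
which proves (1).

\emph{Part (2).} Put $y=B(b,\xi)$ and assume that $\norm{f_b}_{16}=1$. It is enough to prove that $\E[\nu_\tau(y)]\ll\tau^{1/16}$, and we may assume that $\tau\gg n^{-8/15}$. Then $k=\lceil\tau^{3/2}n\rceil$ satisfies $k\asymp\tau^{3/2}n$.

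Let $g\in\mathcal G_\tau$. Write $\tau^{1/16}g$ as a convex combination of the vectors~\eqref{eqn:atoms}, draw $k$ of them independently according to the weights, and let $\tilde g$ be $\tau^{-1/16}$ times their average. By Hoeffding's inequality, each entry of $g-\tilde g$ has $16$th moment $\ll(\tau^{-1/16}/\sqrt{kn})^{16}$. Hence some outcome satisfies
\begin{equation}
\norm{g-\tilde g}_{16}\ll n^{1/16}\tau^{3/16}/s.\label{eqn:maurey}
\end{equation}
Then $O(n\tau^3)$ entries of $g-\tilde g$ exceed $1/(2s)$ in magnitude. Thus both $\chi_\tau(g)$ and $h=\chi_\tau(\tilde g)$ have $O(s)$ nonzero entries, and $\norm h_2\ll s^{-1/2}$. As $g$ varies, the vectors $h$ form a set $\mathcal H$, independent of $\xi$, with
\[
\log(2\abs{\mathcal H})\le\log\bigg(2\binom{16n+k}k\bigg)\ll\tau^{3/2}n\log(1/\tau).
\]
Since $\chi_\tau$ is $1$-Lipschitz, H\"older's inequality and~\eqref{eqn:maurey} give
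\[
\abs{\ip{\chi_\tau(g)-h}y}\ll s^{7/8}\norm{g-\tilde g}_{16}\norm y_{16}\ll\tau^{1/16}n^{-1/16}\norm y_{16}.
\]
As $\norm b_2\le1$, we have $\E[\norm y_{16}]\ll n^{1/16}$. It therefore remains to bound the expectation of $\max_{h\in\mathcal H}\abs{\ip hy}$.

Put $q_h(\theta)=2\sum_uh_u\cos u\theta$. Then $\norm{q_h}_2\ll s^{-1/2}$ and
\[
\ip hy=\operatorname{Re}\int_0^{2\pi}q_h\,f_b\,\overline{f_\xi}\;\frac{d\theta}{2\pi}.
\]
Write $f_b=F_1+F_2$, where $F_1$ is the restriction of $f_b$ to the set on which $\abs{f_b}\le\tau^{-1/8}$. The contribution of $F_1$ is a linear form in $\xi$ whose coefficient vector has Euclidean norm at most $\norm{q_hF_1}_2\ll s^{-1/2}\tau^{-1/8}$. The expected maximum of its magnitude over $\mathcal H$ is therefore
\[
\ll s^{-1/2}\tau^{-1/8}\sqrt{\log(2\abs{\mathcal H})}\ll\tau^{1/8}\sqrt{\log(1/\tau)}.
\]
The contribution of $F_2$ is $\ll s^{-1/2}\norm{F_2f_\xi}_2$, uniformly in $h$. Since $\E[\abs{f_\xi(\theta)}^2]\le n$ and $\norm{F_2}_2^2\le\tau^{14/8}$, this bound has expectation $\ll\tau^{3/8}$. Both contributions are $O(\tau^{1/16})$, as required.
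\end{proof}

Taking $p=2+\log(1/\sigma)$ and $K=(\sigma n)^{-1/p}\norm y_p$ in part (1), we have $\norm v_1\le\sigma nK$ and $\norm v_2^2\le\sigma nK^2$. Hence every random vector $y$ satisfies
\begin{equation}
\E[N_\sigma(y)]\le9\max_u\E[\abs{y_u}^p]^{1/p}+\sigma^{1/20}\E[\nu(y)].\label{eqn:N_moments}
\end{equation}

By a \emph{rounding} of $x\in[-1,1]^n$ we mean a binary sequence with independent entries and expectation $x$.

\begin{lemma}
\label{lem:rounding}
If $A$ is a rounding of $x$, then $\E[\nu(C(A)-C(x))]\ll\norm{f_x}_{16}+\sqrt n$.
\end{lemma}
\begin{proof}
The vector $\xi=A-x$ is subgaussian by Hoeffding's lemma, and $C(A)-C(x)=B(x,\xi)+C(\xi)$. Write $\xi=\xi'+\xi''$ by assigning each entry to one of two classes uniformly at random. Then $C(\xi)$ is the average of $2B(\xi',\xi'')$ over all assignments. For a fixed assignment, $\xi'$ and $\xi''$ are independent and subgaussian. Now apply Lemma~\ref{lem:split}~(2) to $B(x,\xi)$ and, conditionally on $\xi'$, to $B(\xi',\xi'')$.
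\end{proof}

\subsection{~}

We need the following inequality of Maurey and Pisier~\cite[Thm.~2.2]{Pisier}. If $G$ and $G'$ are independent copies of a centred Gaussian vector, $F$ is a smooth vector-valued Lipschitz function, and $\Psi$ is convex, then
\begin{equation}
\E\big[\Psi\big(F(G)-\E[F(G)]\big)\big]\le\E\big[\Psi\big(\tfrac\pi2F'(G)G'\big)\big].\label{eqn:pisier}
\end{equation}

\begin{lemma}
\label{lem:noise}
Let $n/2\le m<n$, put $\rho=1-m/n$, and let $a$ be a binary sequence of length $m$. Let $G\in\R^n$ be a centred Gaussian vector whose covariance matrix has norm at most $\Delta^2$, where $\Delta\ge1$. Let $\phi$ be $\erf$ or $\sin$, applied entrywise. Put $x=(1-\rho)a+\rho\,\phi(G)$ and, given $G$, let $A'$ be a rounding of $x$. Then
\begin{align}
\E[C(A')]&=(1-\rho)^2C(a)+\rho^2\E[C(\phi(G))],\label{eqn:mean}\\
\E[\norm{f_{A'}}_{16}]&\le\norm{f_a}_{16}+O(\Delta\sqrt n).\label{eqn:growth}
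\end{align}
Let $\sigma$ be dyadic and $p=2+\log(1/\sigma)$. Put $\zeta=(\phi'(G_j)G'_j)_j$, where $G'$ is an independent copy of $G$, and suppose that
\begin{equation}
\E[\abs{B_u(x,\zeta)}^p]^{1/p}\le4\sqrt{pn}\quad\text{for all $u$},\label{eqn:hyp}
\end{equation}
which always holds if $\Delta=1$. Then
\begin{equation}
\E\big[N_\sigma\big(C(A')-\E[C(A')]\big)\big]\ll\sqrt{p\rho n}+p+\sigma^{1/20}\Delta\big(\norm{f_a}_{16}+\Delta\sqrt n\big).\label{eqn:noise}
\end{equation}
\end{lemma}
\begin{proof}
We have $\E[C(A')\mid G]=C(x)$ and $\E[\phi(G)]=0$, which gives~\eqref{eqn:mean}. Given $G$, the vector $\zeta/(2\Delta)$ is Gaussian with covariance matrix of norm at most $1$. This proves~\eqref{eqn:hyp} for $\Delta=1$. With~\eqref{eqn:pisier}, it also shows that $\E[\norm{f_{\phi(G)}}_{16}]\ll\Delta\sqrt n$. Hence~\eqref{eqn:growth} holds with $x$ in place of $A'$, and then for $A'$, because $A'-x$ is conditionally subgaussian.

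Write $C(A')-\E[C(A')]=y'+y''$, where $y'=C(A')-C(x)$ and $y''=C(x)-\E[C(x)]$. The derivative of $C(x)$ with respect to $G$ in the direction $G'$ is $\rho B(x,\zeta)$. By~\eqref{eqn:pisier},~\eqref{eqn:hyp}, and Lemma~\ref{lem:split}~(2),
\[
\E[\abs{y''_u}^p]^{1/p}\ll\rho\sqrt{pn}\quad\text{and}\quad\E[\nu(y'')]\ll\Delta\E[\norm{f_x}_{16}].
\]
Lemma~\ref{lem:rounding} gives $\E[\nu(y')]\ll\E[\norm{f_x}_{16}]+\sqrt n$.

Finally, condition on $G$. Since $\abs{x_j}\ge1-2\rho$ for $j<m$, we have $\sum_j(1-x_j^2)\le5\rho n$. The product $A'_jA'_{j+u}$ has variance at most $(1-x_j^2)+(1-x_{j+u}^2)$. Sorting these products by the parity of $\lfloor j/u\rfloor$ expresses $y'_u$ as two sums of independent bounded centred terms. Bernstein's inequality for such sums gives $\E[\abs{y'_u}^p]^{1/p}\ll\sqrt{p\rho n}+p$. Now~\eqref{eqn:noise} follows from~\eqref{eqn:N_moments}.
\end{proof}

If $A$ has an arbitrary distribution on $\{-1,+1\}^n$, let $D(A)$ be the relative entropy of this distribution with respect to the uniform one.

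\begin{lemma}
\label{lem:step}
Let $m$, $n$, $\rho$, and $a$ be as in Lemma~\ref{lem:noise}, and let $w\in\R^{m-1}$ satisfy $\norm w_*\le\rho^3\sqrt n/16$. Then $G$ can be chosen, with $\Delta=1$ and $\phi=\erf$, so that
\[
\E[C(A')]=(1-\rho)^2(C(a)-w).
\]
If $(a,w)$ is random and the construction is performed conditionally on $(a,w)$, then
\[
D(A')\le D(a)+O\big(\rho^{-5}\E[\norm w_2^2]/n\big).
\]
\end{lemma}
\begin{proof}
Put $\ell=n-m=\rho n$. Let $r_u=-(1-\rho)^2w_u/(\rho^2\ell)$ for $0<u<m$ and $r_u=0$ otherwise. For $0\le j,k<n$, put $R_{jk}=r_{\abs{j-k}}$ if $\max\{j,k\}\ge m$ and $R_{jk}=0$ otherwise. Then $\sum_jR_{j,j+u}=\ell r_u$ for all $u>0$. Since $R$ is the difference of two Toeplitz matrices with symbol $2\sum_ur_u\cos u\theta$, we have
\[
\norm R\le4\sqrt m\,\norm w_*/(\rho^2\ell)\le1/4.
\]
Let $\Gamma=I+(\sin(\pi R_{jk}/2))_{j,k}$. The operator norm is submultiplicative under entrywise products, so that $\norm{\Gamma-I}\le\sinh(\pi/8)<1/2$. Let $G$ have covariance matrix $\Gamma-I/2$, and put $W=G+Z/\sqrt2$, where $Z$ is an independent standard Gaussian vector. Then $\E[\sign(W_j)\mid G]=\erf(G_j)$, and the arcsine law gives, for $j\ne k$,
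\[
\E[\erf(G_j)\erf(G_k)]=\E[\sign(W_j)\sign(W_k)]=\tfrac2\pi\arcsin\Gamma_{jk}=R_{jk}.
\]
The first claim now follows from~\eqref{eqn:mean}.

We can generate $A'$ from $(a,W)$ by appending $\ell$ uniform signs to $a$ and then replacing the $j$th entry by $\sign(W_j)$ with probability $\rho$, independently for each $j$. This rule would produce the uniform distribution if $a$ were uniform and $W$ were an independent standard Gaussian vector. By the data processing inequality, the chain rule, and convexity, $D(A')-D(a)$ is at most the expected relative entropy of $N(0,\Gamma)$ with respect to $N(0,I)$. The eigenvalues $\gamma_i$ of $\Gamma$ lie in $[1/2,3/2]$, and so this relative entropy is
\[
\frac12\sum_i(\gamma_i-1-\log\gamma_i)\le\frac12\sum_i(\gamma_i-1)^2\ll\sum_{j,k}R_{jk}^2\ll\frac{\norm w_2^2}{\rho^5n}.\qedhere
\]
\end{proof}

\begin{proposition}
\label{pro:correct}
There is an absolute constant $c>0$ with the following property. Let $\rho>0$ and dyadic $\sigma$ satisfy $1/n\le\sigma\le\rho^{100}$ and $\rho\log(1/\sigma)\le c$. Let $A$ be a binary sequence of length $m=n-\lceil\rho n\rceil$, drawn from any distribution with $\E[\norm{f_A}_{16}]\le\rho^{-2}\sqrt n$. Let $w\in\R^{m-1}$ be a function of $A$ with $\norm w_*\le\rho^4\sqrt n$. Then there is a binary sequence $A'$ of length $n$, jointly distributed with $A$, such that
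\[
D(A')\le D(A)+O\big(\rho^{-5}(\E[\norm w_2^2]/n+\sigma n)\big)
\]
and, with probability at least $3/4$,
\[
M(A')\le\norm{C(A)-w}_\infty+O\big(\sqrt{\rho n\log(1/\sigma)}\big).
\]
\end{proposition}
\begin{proof}
If $c$ is small, then $\rho$ is small and $n$ is large. Put $\sigma_j=2^{-100j}\sigma$ and let $J$ be the least positive integer with $\sigma_Jn\le1$. Put $n_j=n-\lceil2^{-j}\rho n\rceil$ for $0\le j<J$ and $n_J=n$. For $j<J$, we have $2^{-j}\rho\ge\sigma_j^{1/100}\ge n^{-1/100}$, and so
\[
\rho_j:=1-n_j/n_{j+1}\asymp2^{-j}\rho.
\]

We construct sequences $A^{(j)}$ of length $n_j$ and vectors $w_j\in\R^{n_j-1}$, starting from $A^{(0)}=A$ and $w_0=w$. For $j<J$, obtain $A^{(j+1)}$ by applying Lemma~\ref{lem:step} to $(A^{(j)},w_j)$ with fresh randomness. Then
\begin{equation}
C(A^{(j+1)})=(1-\rho_j)^2\big(C(A^{(j)})-w_j\big)+y_{j+1},\label{eqn:recurrence}
\end{equation}
where $y_{j+1}$ is the deviation from the conditional mean. Write $t_{j+1}=N_{\sigma_{j+1}}(y_{j+1})$, the norm being taken in $\R^{n_{j+1}-1}$. If $t_{j+1}\le\sqrt n$, choose a decomposition $y_{j+1}=z_{j+1}+w_{j+1}$ attaining the minimum in~\eqref{eqn:def_N}. Otherwise, put $w_{j+1}=0$. In either case, for $j\ge1$,
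\[
\norm{w_j}_*\le\sigma_j^{1/16}\sqrt n\le(2^{-j}\rho)^6\sqrt n\quad\text{and}\quad\norm{w_j}_2^2\le\sigma_jn^2.
\]
Hence Lemma~\ref{lem:step} is applicable at every step. Put $A'=A^{(J)}$. The bound for $D(A')$ follows from $\sum_j\rho_j^{-5}\sigma_j\ll\rho^{-5}\sigma$.

By~\eqref{eqn:growth}, we have $\E[\norm{f_{A^{(j)}}}_{16}]\ll(\rho^{-2}+j)\sqrt n$. For $j<J$, the number $p=2+\log(1/\sigma_{j+1})$ satisfies $p\ll(j+1)\log(1/\sigma)$ and $p\ll\log n\ll\rho_jn$. Thus~\eqref{eqn:noise} gives
\begin{align*}
\sum_{j=1}^J\E[t_j]&\ll\sum_{j\ge0}\Big(\sqrt{2^{-j}(j+1)\rho n\log(1/\sigma)}+(2^{-j}\rho)^5(\rho^{-2}+j)\sqrt n\Big)\\
&\ll\sqrt{\rho n\log(1/\sigma)}.
\end{align*}
With probability at least $3/4$, the sum $\sum_jt_j$ is at most four times its expectation, and hence at most $\sqrt n$ if $c$ is small. In that case all the decompositions are made, and~\eqref{eqn:recurrence} implies
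\[
\norm{C(A')-w_J}_\infty\le\norm{C(A)-w}_\infty+\sum_{j=1}^Jt_j.
\]
Since $\norm{w_J}_\infty\le\norm{w_J}_2\le\sqrt{\sigma_Jn}\,t_J\le t_J$, the proof is complete.
\end{proof}

\section{Proofs of Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:gumbel}]
Put $X_n=\lambda_n(M(A_n)/\sqrt n-\lambda_n)$ and $x_1=2\log\log n$. Apply Proposition~\ref{pro:moments} with $\lambda=\lambda_n+x/\lambda_n$. Then $X_n\le x$ if and only if $Z=0$, and $\Lambda\sim e^{-x}$ uniformly for $\abs x\le x_1$. For fixed $x$, the factorial moments of $Z$ converge to those of a Poisson variable with mean $e^{-x}$. Hence $\Pr[X_n\le x]\to\exp(-e^{-x})$.

The limit distribution has mean $\gamma$, so it remains to show that $(X_n)$ is uniformly integrable. For $\abs x\le x_1$, Markov's and Chebyshev's inequalities give
\[
\Pr[X_n>x]\le\Lambda\ll e^{-x}\quad\text{and}\quad\Pr[X_n\le x]\le1/\Lambda+O(n^{-1/11})\ll e^x.
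\]
For $x>x_1$, the union bound and~\eqref{eqn:hoeffding} give $\Pr[X_n>x]\ll(\log n)^{3/2}e^{-x}\le e^{-x/4}$. Finally, $X_n\ge-2\log n$ always, and $\Pr[X_n\le-x_1]\ll(\log n)^{-2}$. Therefore $\Pr[\abs{X_n}>x]\ll x^{-2}$ for all $x\ge1$, which is enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
The upper bound is Proposition~\ref{pro:upper}. For the lower bound, put $T=ne^{-\lambda^2/2}\ge1$ and $\rho=\lambda^{-5}$, and choose dyadic $\sigma$ with
\[
\lambda^2e^{-\lambda^2/2}\le\sigma<2\lambda^2e^{-\lambda^2/2}.
\]
For large $\lambda$, these parameters satisfy the conditions of Proposition~\ref{pro:correct}. Let $A$ be uniform of length $m=n-\lceil\rho n\rceil$. Then $D(A)=0$ and $\E[\norm{f_A}_{16}]\ll\sqrt n$.

Apply Lemma~\ref{lem:split}~(1) in $\R^{m-1}$ with $y=C(A)$ and $K=(\lambda-2/\lambda)\sqrt n$. By~\eqref{eqn:hoeffding},
\[
\E[v_u]\ll\lambda^{-1}e^{-\lambda^2/2}\sqrt n\quad\text{and}\quad\E[v_u^2]\ll\lambda^{-2}e^{-\lambda^2/2}n,
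\]
and Lemma~\ref{lem:rounding} with $x=0$ gives $\E[\nu(y)]\ll\sqrt n$. Hence the last three terms in Lemma~\ref{lem:split}~(1) have total expectation $O(\sqrt n/\lambda^2)$. Therefore, with probability at least $3/4$,
\[
N_\sigma(C(A))\le(\lambda-1/\lambda)\sqrt n.
\]
On this event, let $C(A)=z+w$ attain the minimum in~\eqref{eqn:def_N}. Otherwise, put $w=0$. Then $\norm w_*\le\sigma^{1/16}\lambda\sqrt n\le\rho^4\sqrt n$ and $\norm w_2^2\le\sigma\lambda^2n^2$.

Proposition~\ref{pro:correct} now supplies $A'$ of length $n$ such that $D(A')\ll\rho^{-5}\lambda^2\sigma n\ll\lambda^{29}T$ and, with probability at least $1/2$,
\[
M(A')\le\big(\lambda-1/\lambda+O(\lambda^{-3/2})\big)\sqrt n\le\lambda\sqrt n.
\]
Write $q=\Pr[M(A_n)\le\lambda\sqrt n]$. The data processing inequality, applied to this event, gives $D(A')\ge\frac12\log(1/q)-\log2$. Thus $q\ge\exp(-\lambda^{30}T)$ for large $\lambda$. Taking $\lambda=\lambda_0$, we obtain $\mu(n)\le\lambda_0\sqrt n$ for all $n\ge e^{\lambda_0^2/2}$.
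\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
We first add a random sequence that fills the gaps in $\abs{f_a}^2$. Put $\ell=\lceil\rho n\rceil$, $m'=m+\ell$, and $\rho'=\ell/m'\asymp\rho$. Choose dyadic $\sigma\in(\rho^{100}/2,\rho^{100}]$ and put $p=2+\log(1/\sigma)$. By the Fej\'er--Riesz theorem, there is $h\in\R^m$ with
\[
\abs{f_h}^2=(1+\rho^8)m-\abs{f_a}^2.
\]
Then $C(h)=-C(a)$, $\norm h_2^2=\rho^8m$, and $\abs{f_h}^2\le2m$. Let $Z_0,\dots,Z_{\ell-1}$ be independent standard Gaussian variables and define $G\in\R^{m'}$ by
\[
G_j=\frac{1-\rho'}{\rho'\sqrt\ell}\sum_kh_{j-k}Z_k.
\]
Its covariance matrix $\Gamma$ satisfies $\norm\Gamma\ll\rho^{-3}$ and $\Gamma_{jj}\ll\rho^5$. Moreover,
\[
\E[\abs{f_G(\theta)}^2]\ll\rho^{-2}n\quad\text{and}\quad\rho'^2\E[C(G)]=-(1-\rho')^2C(a).
\]
Let $A$ be the sequence of length $m'$ that Lemma~\ref{lem:noise} produces from $a$ and $G$, with $\phi=\sin$ and $\Delta\asymp\rho^{-3/2}$. By~\eqref{eqn:mean}, the vector $w'=\E[C(A)]$ equals $\rho'^2\E[C(\sin G)-C(G)]$. The Gaussian Poincar\'e inequality gives
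\[
\E\big[\abs{f_{\sin G}(\theta)-f_G(\theta)}^2\big]\le\norm\Gamma\sum_j\E[(1-\cos G_j)^2]\ll\rho^7n.
\]
By the Cauchy--Schwarz inequality, $\E[\abs{f_{\sin G}(\theta)}^2-\abs{f_G(\theta)}^2]=O(\rho^{5/2}n)$ uniformly in $\theta$. Hence $\norm{w'}_*\ll\rho^{9/2}\sqrt n$.

Next we verify~\eqref{eqn:hyp}. The coefficient of $G'_j$ in $B_u(x,\zeta)$ is
\[
(x_{j+u}+x_{j-u})\cos G_j=(1-\rho')(a_{j+u}+a_{j-u})+O(\abs{G_j}+\abs{G_{j+u}}+\abs{G_{j-u}}).
\]
By Parseval's identity, $B_u(a,G')$ has variance $\ll\norm{f_af_h}_2^2/(\rho^2\ell)\ll\rho^5n$. Given $G$, the Gaussian variable $B_u(x,\zeta)$ therefore has standard deviation $\ll\rho^{5/2}\sqrt n+\rho^{-3/2}\norm G_2$. Since $\E[\norm G_2^p]^{1/p}\ll\sqrt{p\rho^5n}$, the left-hand side of~\eqref{eqn:hyp} is $O(\rho p\sqrt n)$. This is at most $4\sqrt{pm'}$ for small $\rho$.

By~\eqref{eqn:growth},~\eqref{eqn:noise}, and Markov's inequality, we can now fix an outcome $A$ with
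\[
\norm{f_A}_{16}\le\rho^{-2}\sqrt n\quad\text{and}\quad N_\sigma(C(A)-w')\ll\sqrt{\rho n\log(1/\rho)}.
\]
Thus $C(A)=z+w'+w''$, where $\norm z_\infty\ll\sqrt{\rho n\log(1/\rho)}$ and $\norm{w''}_*\le\rho^6\sqrt n$. Then $\norm{w'+w''}_*\le\rho^4\sqrt n$, and the theorem follows from Proposition~\ref{pro:correct}, applied to this fixed $A$ with $w=w'+w''$.
\end{proof}

\end{document}
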